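\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\title{Sharp Uniform Diameter Bounds in Branch Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ad}{ad}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Lie}{\mathfrak{L}}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to a constant factor, the worst-case diameter of every finite quotient $Q$ of the Grigorchuk $2$-group. It is $\Theta((\log\lvert Q\rvert)^{1/\alpha})$, where $\alpha\approx0.7674$ is the growth exponent of the group. For the finite quotients of the Gupta-Sidki $p$-groups we obtain polylogarithmic bounds whose degree is less than $3/2$ for every $p$, and tends to the optimal value $1$ as $p\to\infty$. The proofs combine an unbalanced form of the Solovay-Kitaev procedure with word substitutions that work for all generating sets.
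\end{abstract}

\section{Introduction}

For a generating set $S$ of a group $G$, write $\lvert g\rvert_S$ for the length of a shortest word in $S\cup S^{-1}$ representing $g$, and $B_S(R)$ for the set of elements of length at most $R$. When $G$ is finite, put
\[
\diam(G,S)=\max_{g\in G}\lvert g\rvert_S,\qquad \diam(G)=\max_{\langle S\rangle=G}\diam(G,S).
\]
Bradford \cite{Brad} proved that $\diam(G)$ is polylogarithmic in $\lvert G\rvert$ for the congruence quotients of the Grigorchuk and Gupta-Sidki groups. Our subject is the degree of the polylogarithm.

\subsection{Statement of Results}

Let $\lambda\approx2.4675$ be the real root of $t^3-t^2-2t-4$, and let $\alpha=\log2/\log\lambda$. Thus $1/\alpha\approx1.303$.

\begin{thm}\label{mainGrig}
Every non-trivial finite quotient $Q$ of the Grigorchuk $2$-group $\G$ satisfies
\[
\diam(Q)=\Theta\big((\log\lvert Q\rvert)^{1/\alpha}\big),
\]
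with absolute implied constants. In particular, for $n\geq2$,
\[
\diam(\G/\Stab_{\G}(n))=\Theta(\lambda^n),\qquad
\diam(\G/\gamma_n(\G))=\Theta(n^{1/\alpha}).
\]
\end{thm}

Theorems 1.1 and 1.2 of \cite{Brad} give the upper bounds $O(35^n)$ and $O(n^{5.129\ldots})$ for these two sequences. The lower bounds were noted in \cite[Corollary 7.4]{Brad}, and that paper ends by leaving open whether their exponent is close to the truth. Theorem \ref{mainGrig} shows that it is exact, and that no generating set is worse than the standard one by more than a constant factor.

For an odd prime $p$, put
\[
\Lambda_p=p-1+\sqrt{1+\tfrac12(p-1)(p^2-5)},\qquad
\kappa_p=\min(\Lambda_p,11p).
\]

\begin{thm}\label{mainGS}
Every non-trivial finite quotient $Q$ of the Gupta-Sidki $p$-group $\Gamma_{(p)}$ satisfies
\[
\diam(Q)=O_p\big((\log\lvert Q\rvert)^{\log\kappa_p/\log p}\big).
\]
In particular, $\diam(\Gamma_{(p)}/\Stab_{\Gamma_{(p)}}(n))=O_p(\kappa_p^n)$.
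\end{thm}

We have $\Lambda_p<p^{3/2}$: this is a direct check for $p\leq7$, and follows from $\Lambda_p<p-1+p^{3/2}/\sqrt2$ for $p\geq11$. Hence
\[
\frac{\log\kappa_p}{\log p}<\frac32\qquad\text{and}\qquad
\frac{\log\kappa_p}{\log p}\leq1+\frac{\log11}{\log p}.
\]
As $Q$ has two generators, $\diam(Q)\geq\log\lvert Q\rvert/\log5$. So the degree is asymptotically optimal as $p\to\infty$, although we do not determine the optimal degree for any fixed odd $p$. In \cite[Theorems 1.3 and 1.4]{Brad} the role of $\kappa_p$ is played by $3\cdot4^p-2^p(p+8)+7$, and the degree has order $p/\log p$. For $p=3$ we have $\kappa_3=2+\sqrt5$, and the degree falls from about $4.287$ to about $1.314$.

\begin{thm}\label{centralGS}
Let $\tau_p$ be the positive root of $t^2-(p-1)t-1$. Then
\[
\diam(\Gamma_{(p)}/\gamma_n(\Gamma_{(p)}))=O_p\big(n^{\log\kappa_p/\log\tau_p}\big).
\]
\end{thm}

This extends \cite[Theorem 1.5]{Brad} from $p=3$ to all odd primes. For $p=3$ it lowers the exponent from about $5.343$ to about $1.638$.

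\subsection{Background and Structure of the Paper}

The level quotients above are transitive permutation groups, so the theorem of Babai and Seress \cite{BabSer} bounds their diameters quasipolynomially in $\log\lvert G\rvert$. Bradford obtained polynomial bounds using the Solovay-Kitaev procedure, which had been brought to finite groups by Gamburd and Shahshahani \cite{GamSha} and Dinai \cite{Dinai}. More recently Eberhard, Maini, Sabatini and Tracey \cite[Theorem 1.2]{EMST} proved that a finite soluble group $G$ of derived length $L$ satisfies
\[
\diam(G)\leq\varepsilon_0\,4^{L-1}(\log_2\lvert G\rvert)^2,
\]
where $\varepsilon_0$ is the largest exponent of a factor of the derived series. For our quotients of level $n$ this gives $O_p(\varepsilon_0(4p^2)^n)$, with $p=2$ for $\G$; the quotients of $\G$ are among the examples discussed in their paper. An estimate of this shape is always at least quadratic in $\log\lvert G\rvert$.

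The constant $\alpha$ first arose in the following result.

\begin{thm}[Bartholdi \cite{Bar98}]\label{Barthm}
There is a constant $C$ such that the standard generating set $S$ of $\G$ satisfies $\lvert B_S(R)\rvert\leq\exp(CR^{\alpha})$ for all $R\geq1$.
\end{thm}

Erschler and Zheng \cite{ErsZhe} showed, by means of random walks with non-trivial Poisson boundary, that $\alpha$ cannot be lowered here. We do not use their theorem, which follows from ours (Section \ref{growthsect}).

The usual Solovay-Kitaev step takes commutators of two elements, both supplied by the induction hypothesis. In our version only one entry of each commutator is supplied in this way. The other comes from a fixed list of words in a few specially constructed elements, which we call a \emph{frame}. We can then descend $k$ levels of the tree with only $O(p^k)$ appeals to the induction hypothesis. Consequently the diameter is governed by the length of the frames, provided this grows exponentially faster than $p^n$. Short frames are produced by substitutions on triples of group elements.

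Several of these ingredients have precedents. Kuperberg's algorithm for compact Lie groups \cite{Kup} similarly separates the construction of short words near the identity from the task of steering them. The use of cancellation in recursively defined words is in the spirit of Elkasapy and Thom \cite{ElkTho}. Powers are used in place of commutators in \cite{Brad,Brad2}. For the standard generators of $\G$, Bartholdi and Erschler \cite{BarErs} introduced a substitution of growth rate $\lambda$, which is also central to \cite{ErsZhe}. Its analysis uses the relations between those generators, whereas ours needs to know its inputs only modulo $[\G,\G]$. This is the source of the uniformity in Theorem \ref{mainGrig}.

Section \ref{prelimsect} collects facts on commutators in $p$-groups and on the groups $\G$ and $\Gamma_{(p)}$. Section \ref{SKsect} reduces diameter bounds to the construction of frames. Theorem \ref{mainGrig} is proved in Section \ref{Grigsect}, and Theorems \ref{mainGS} and \ref{centralGS} in Section \ref{GSsect}. Section \ref{growthsect} records consequences for spectral gap and growth.

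\section{Preliminaries}\label{prelimsect}

Groups act on the right. We write $g^h=h^{-1}gh$, $[g,h]=g^{-1}g^h$ and $G'=[G,G]$.

\subsection{Commutator Relations}

Let $P$ be a finite $p$-group. Its \emph{Zassenhaus series} is defined by $P_1=P$ and $P_j=[P_{j-1},P]\,(P_{\lceil j/p\rceil})^p$ for $j\geq2$, so that $P_2$ is the Frattini subgroup. We use the following classical facts \cite[Chapters 11 and 12]{DDMS}. One has $[P_i,P_j]\leq P_{i+j}$ and $(P_j)^p\leq P_{pj}$. Commutators and $p$th powers make
\[
\Lie=\bigoplus_{j\geq1}P_j/P_{j+1}
\]
into a restricted Lie algebra over $\Fp$, which is generated as such by $P_1/P_2$.

Put $N_j=[P_j,P]$. These subgroups descend from $N_1=P'$ to the trivial group.

\begin{lem}\label{linearlem}
Suppose that $w_1,\ldots,w_m\in P_j$ generate $P_j$ modulo $P_{j+1}$. Then
\[
(u_1,\ldots,u_m)\mapsto[w_1,u_1]\cdots[w_m,u_m]N_{j+1}
\]
maps $P^{(\times m)}$ onto $N_j/N_{j+1}$, and its value depends only on the cosets $u_iP'$.
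\end{lem}

\begin{proof}
As $N_j\leq P_{j+1}$, the group $N_j/N_{j+1}$ is central in $P/N_{j+1}$. The identities $[w,uv]=[w,v][w,u]^v$ and $[vw,u]=[v,u]^w[w,u]$ then show that commutation induces a bilinear map
\[
P_j/P_{j+1}\times P/P'\to N_j/N_{j+1},
\]
whose values generate the target. The map in the statement is therefore a homomorphism which factors through $(P/P')^{(\times m)}$, and its image contains all these values.
\end{proof}

We shall choose the $w_i$ among the values of certain words, called \emph{monomials}. Each of $d$ given letters is a monomial of weight $1$ and depth $0$. If $v,w$ are monomials of weights $i,j$ and depths $s,t$, then $[v,w]$ is a monomial of weight $i+j$ and depth $1+\max(s,t)$, and $v^p$ is one of weight $pi$ and depth $1+s$. A monomial of depth $t$ has length at most $(2p)^t$. The value of a monomial of weight $j$ at any $d$-tuple in $P$ lies in $P_j$. Its class modulo $P_{j+1}$ can be computed in $\Lie$, and so depends only on the tuple modulo $P_2$.

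\begin{lem}\label{monomiallem}
Let $P=\langle y_1,\ldots,y_d\rangle$ have order $p^{\Delta}>1$. Suppose that $P$ has a series of normal subgroups with $\ell$ factors, all elementary abelian. Then there are $\Delta$ monomials, each of depth at most $\ell(1+(p-1)\log_2\Delta)$, whose values at $(y_1P_2,\ldots,y_dP_2)$ form a basis of $\Lie$.
\end{lem}

Apart from the bound on depth, this only says that the $y_iP_2$ generate $\Lie$. The bound on depth matters only for the estimate involving $11p$; in particular Theorem \ref{mainGrig} does not depend on it.

\begin{proof}
Let $V_t\subseteq\Lie$ be the span of the values of the monomials of depth at most $t$, and let $\sigma=\lfloor(p-1)\log_2\Delta\rfloor$. A normal subgroup $N$ of $P$ determines the restricted ideal $\bigoplus_j(N\cap P_j)P_{j+1}/P_{j+1}$. So the given series yields a chain of restricted ideals from $\Lie$ to $0$, with $\ell$ factors, each abelian with zero $p$-map. It suffices to prove, for consecutive terms $I\supseteq I^*$, that
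\[
V_t+I=\Lie\quad\Longrightarrow\quad V_{t+1+\sigma}+I^*=\Lie.
\]
Factoring out $I^*$, we assume that $I$ is abelian with zero $p$-map.

Choose values $e_1,\ldots,e_m$ of monomials of depth at most $t$ which form a basis of a vector space complement $E$ to $I$. Then $V_{t+1}=E\oplus M_0$, where $M_0=V_{t+1}\cap I$. Put $M_{s+1}=M_s+[E,M_s]$ and $M=\bigcup_sM_s\subseteq I$. Since $[e_i,e_j]$ and $e_i^{[p]}$ lie in $V_{t+1}$, the space $E+M$ is a restricted subalgebra containing $V_0$. Hence $E+M=\Lie$. As $M_s\subseteq V_{t+1+s}$, it remains to prove that $M=M_{\sigma}$.

As operators on $I$, both $[\ad e_i,\ad e_j]$ and $(\ad e_i)^p$ are linear combinations of $\ad e_1,\ldots,\ad e_m$. So $\bigoplus_{s\geq0}M_s/M_{s-1}$, with $M_{-1}=0$, is a graded module over
\[
\Fp[\xi_1,\ldots,\xi_m]/(\xi_1^p,\ldots,\xi_m^p),
\]
where $\xi_i$ acts through $\ad e_i$. It is generated by $M_0$. Suppose that its part of degree $s$ is non-zero. Then $\xi^{\mathbf r}v\neq0$ for some $v\in M_0$ and some exponent vector $\mathbf r$ of total degree $s$. Fix $v$, and take $\mathbf r$ lexicographically least.

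We claim that the vectors $\xi^{\mathbf q}v$, for $\xi^{\mathbf q}$ dividing $\xi^{\mathbf r}$, are linearly independent. If not, one of them, say $\xi^{\mathbf q}v$, is a combination of others with the same degree and lexicographically smaller exponents. Multiplying by $\xi^{\mathbf r-\mathbf q}$ and using the minimality of $\mathbf r$ gives $\xi^{\mathbf r}v=0$, a contradiction. At least $s/(p-1)$ entries of $\mathbf r$ are non-zero, so $2^{s/(p-1)}\leq\Delta$. Thus $s\leq\sigma$.
\end{proof}

\subsection{Groups Acting on Regular Rooted Trees}

The vertices of the $p$-ary rooted tree are the words over $\Fp$, and level $n$ consists of the words of length $n$. The \emph{section} $g_v$ of an automorphism $g$ at a vertex $v$ is defined by $(vw)^g=v^gw^{g_v}$, so that $(gh)_v=g_vh_{v^g}$. If $g$ fixes level $1$ we write $g=(g_0,\ldots,g_{p-1})$.

From now on $\Gamma$ is either $\G$, in which case $p=2$, or $\Gamma_{(p)}$. We write $\Stab(n)=\Stab_{\Gamma}(n)$ for the subgroup of $\Gamma$ fixing level $n$ pointwise. The following facts are standard \cite{BaGrSu,dlHa,Garr}. The group $\Gamma$ is an infinite $p$-group, and is transitive on each level. All sections of its elements lie in $\Gamma$, and the map $g\mapsto g_v$ takes the stabiliser of $v$ onto $\Gamma$. There is a normal subgroup $K\leq\Stab(1)$ of finite index, specified below, which contains every $(g_0,\ldots,g_{p-1})$ with all $g_i\in K$.

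Let $K_n$ be the group of automorphisms which fix level $n$ and have all their sections on that level in $K$. (It is denoted $K^{(\times p^n)}$ in \cite{Brad}.) The $K_n$ form a descending chain of normal subgroups of finite index in $\Gamma$, with $K_0=K$ and $K_n\leq\Stab(n+1)$. Taking sections gives an isomorphism
\begin{equation}\label{producteqn}
K_n/K_{n+k}\cong(K/K_k)^{(\times p^n)}.
\end{equation}
In particular $\log\lvert\Gamma:K_n\rvert=O_p(p^n)$.

\subsubsection{The Grigorchuk $2$-Group}

The group $\G$ is generated by the automorphism $a$ which changes the first letter of a word, together with
\[
b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
\]
These four elements are involutions, $bcd=1$ and $(ad)^4=1$. We take $K$ to be the normal closure of $x=[a,b]=(ca,ac)$. By \cite[Chapter VIII]{dlHa},
\begin{equation}\label{Grigfacts}
\G/\G'\cong C_2^{(\times3)},\qquad
\G/K=\langle a,d\rangle\times\langle b\rangle\cong D_8\times C_2,\qquad
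K/K_1\cong C_4.
\end{equation}

\subsubsection{The Gupta-Sidki $p$-Groups}

For $p$ odd, $\Gamma=\Gamma_{(p)}$ is generated by the automorphism $a$ which adds $1$ to the first letter of a word, together with $b=(a,a^{-1},1,\ldots,1,b)$. We take $K=\Gamma'$. By \cite[Proposition 2.2]{Garr}, $\Gamma/K\cong\Fp^2$ with basis $aK,bK$, and $\Stab(1)'=K_1$.

Let $e_a,e_b:\Gamma\to\Fp$ be the coordinates with respect to this basis, so that $\Stab(1)=\ker e_a$. For $z\in\Stab(1)$ and $i\in\Fp$, put
\[
\pi_i(z)=z_iK\in\Gamma/K,\qquad\nu_z(i)=e_b(z_i).
\]
Both are homomorphisms in $z$. The $\pi_i$ embed $K/K_1$ in $(\Gamma/K)^{(\times p)}$, so $K/K_1$ is elementary abelian. The formula for the sections of a product gives
\begin{equation}\label{shifteqn}
\pi_i(z^g)=\pi_{i-e_a(g)}(z)\qquad(g\in\Gamma).
\end{equation}
Moreover
\begin{equation}\label{nueqn}
e_a(z_i)=\nu_z(i-1)-\nu_z(i-2),\qquad\sum_{i\in\Fp}\nu_z(i)=e_b(z).
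\end{equation}
Indeed these identities hold for $z=b$, hence for the conjugates $b^{a^j}$, and these generate $\Stab(1)$.

\subsubsection{Normal Subgroups}

The next two lemmas are well known. The second uses the double commutator argument of \cite{Grig}.

\begin{lem}\label{Klem}
For both $\G$ and $\Gamma_{(p)}$, we have $K_2\leq K'$ and $K\not\leq\Stab(2)$.
\end{lem}

\begin{proof}
In $\G$, clearly $x\notin\Stab(2)$. As in \cite[Lemma 3.5]{Brad}, we compute
\[
[ca,x]=(bad,ca)(ca,ac)=(x^{-1},1).
\]
So $[x,(x,1)]\in K'$ fixes level $2$, with section $x^{-1}$ at the vertex $00$ and trivial sections at the other three vertices. Its normal closure in $\G$ is $K_2$.

In $\Gamma_{(p)}$, products of the $b^{a^j}$ realise every function $\Fp\to\Fp$ as some $\nu_z$. The functions $i\mapsto1$ and $i\mapsto i$ have sum zero, so by (\ref{nueqn}) they come from elements of $K$, and
\begin{equation}\label{subdirecteqn}
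\pi_i(K)=\Gamma/K\quad\text{for all }i\in\Fp.
\end{equation}
As $K_1\leq K$, each map $z\mapsto z_i$ takes $K$ onto $\Gamma$. Hence $K\not\leq\Stab(2)$, and $K'\geq[K,K_1]=[\Gamma,K]^{(\times p)}$. Finally $\Stab(1)=\langle b\rangle K$, so $K_1=\Stab(1)'\leq[\Gamma,K]$.
\end{proof}

By Lemma \ref{Klem}, for $n\geq2$ the image of $K_{n-2}$ in $\Gamma/\Stab(n)$ has order at least $p^{p^{n-2}}$. Therefore
\begin{equation}\label{indexeqn}
\log\lvert\Gamma:\Stab(n)\rvert=\Theta_p(p^n)\qquad(n\geq1).
\end{equation}

\begin{lem}\label{sandwichlem}
If $N\vartriangleleft\Gamma$ and $N\not\leq\Stab(m)$, then $K_{m+2}\leq N$.
\end{lem}

\begin{proof}
Let $g\in N$ move a vertex $v$ of level $m$. For $y\in K$, let $\hat y\in K_m$ have section $y$ at $v$ and trivial sections on the rest of the level. For $y,z\in K$, the element $\hat y^g$ commutes with both $\hat y$ and $\hat z$. So $N$ contains $[[\hat y,g],\hat z]=[\hat y^{-1},\hat z]$. Thus $N$ contains the copy of $K'$ at $v$, and by transitivity the copy at every vertex of level $m$. Now apply Lemma \ref{Klem}.
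\end{proof}

\section{An Unbalanced Solovay-Kitaev Procedure}\label{SKsect}

Let $S$ be a generating set of $\Gamma$, possibly infinite, and write $\lvert g\rvert=\lvert g\rvert_S$. Let $D_S(n)$ be the diameter of $\Gamma/K_n$ with respect to the image of $S$. Implied constants may depend on $p$, but never on $S$.

\begin{lem}\label{quotientlem}
Let $\mu>1$, and suppose that $D_S(n)=O(\mu^n)$ for all $S$. Then $\diam(\Gamma/N)=O(\mu^n)$ whenever $K_n\leq N\vartriangleleft\Gamma$. Moreover
\[
\diam(Q)=O\big((\log\lvert Q\rvert)^{\log\mu/\log p}\big)
\]
for every non-trivial finite quotient $Q$ of $\Gamma$.
\end{lem}

\begin{proof}
Given a generating set $\bar S$ of $\Gamma/N$, the full preimage $S$ of $\bar S\cup\{1\}$ generates $\Gamma$, and $\diam(\Gamma/N,\bar S)\leq D_S(n)$. This proves the first claim.

If $Q=\Gamma/N$ is finite then $N\neq1$, so there is a largest $m\geq0$ with $N\leq\Stab(m)$. Lemma \ref{sandwichlem} gives $K_{m+3}\leq N$, so $\diam(Q)=O(\mu^m)$. By (\ref{indexeqn}), or trivially if $m=0$, we have $p^m=O(\log\lvert Q\rvert)$.
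\end{proof}

\begin{defn}
A \emph{frame} of level $n$, rank $d$ and size $r$ is a family of $r$ tuples, each consisting of $d$ elements of $K_n$, with the following property. For every vertex $v$ of level $n$ there is a tuple in the family whose sections at $v$ generate $K$ modulo $K_2$. The \emph{length} of the frame is the largest value of $\lvert y\rvert$ over the entries $y$ of its tuples.
\end{defn}

The sections at different vertices need not be related in any way, and no condition is imposed on them beyond their classes modulo $K_2$. Nevertheless a frame allows us to descend arbitrarily many levels.

\begin{propn}\label{keypropn}
There is a constant $C=C(p,d)$ with the following property. If there is a frame of level $n$, rank $d$, size $r$ and length at most $L$, then for all $k\geq3$,
\begin{equation}\label{keyeqn}
D_S(n+k)\leq Crp^k\big(D_S(n+2)+e^{Ck^2}L\big).
\end{equation}
\end{propn}

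\begin{proof}
Let $P=K/K_k$, and identify $K_n/K_{n+k}$ with $P^{(\times p^n)}$ by (\ref{producteqn}). We have $\lvert P\rvert=p^{\Delta}$ with $\Delta=O(p^k)$. The chain of the $K_i/K_k$ refines to a series of normal subgroups of $P$ with at most $2k$ factors, all elementary abelian. By Lemma \ref{Klem},
\begin{equation}\label{frattinieqn}
K_2/K_k\leq P'\leq P_2.
\end{equation}

The generating $d$-tuples of $P$ thus fall into at most $\lvert K:K_2\rvert^d$ classes modulo $P_2$, a number independent of $k$. Apply Lemma \ref{monomiallem} to one tuple from each class. In total we obtain $O(p^k)$ monomials, each of length $e^{O(k^2)}$. Evaluate every one of them at every tuple of the frame. This gives a list $w_1,\ldots,w_M\in K_n$ with
\[
M=O(rp^k),\qquad\lvert w_i\rvert\leq e^{O(k^2)}L.
\]
Let $\mathcal I_j$ be the set of indices $i$ for which $w_i$ comes from a monomial of weight $j$. At any vertex $v$ of level $n$, the coordinates of the $w_i$ with $i\in\mathcal I_j$ all lie in $P_j$. They also generate $P_j$ modulo $P_{j+1}$. Indeed, by (\ref{frattinieqn}) some tuple of the frame generates $P$ at $v$, and our list includes the monomials chosen for its class.

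Suppose that $z\in K_n$ has all its coordinates in $N_j=[P_j,P]$. Apply Lemma \ref{linearlem} separately in each coordinate. Since $K_n$ maps onto the full direct product $P^{(\times p^n)}$, the solutions assemble into elements $u_i\in K_n$ such that
\begin{equation}\label{layereqn}
z\equiv\prod_{i\in\mathcal I_j}[w_i,u_i]\quad\text{modulo }N_{j+1}\text{ in every coordinate.}
\end{equation}
Choose $\tilde u_i\in u_iK_{n+2}$ with $\lvert\tilde u_i\rvert\leq D_S(n+2)$. Then $\tilde u_i\in K_n$, and by (\ref{frattinieqn}) its coordinates agree with those of $u_i$ modulo $P'$. By Lemma \ref{linearlem}, the congruence (\ref{layereqn}) still holds with $\tilde u_i$ in place of $u_i$.

An element of $K_{n+2}$ has all its coordinates in $N_1=P'$. Apply the previous paragraph to it with $j=1$, then to the resulting error with $j=2$, and so on until $N_j=1$. This expresses the element, modulo $K_{n+k}$, as a product of commutators $[w_i,\tilde u_i]$ in which each index $i$ occurs at most once. Since $\Gamma=B_S(D_S(n+2))K_{n+2}$, we obtain
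\[
D_S(n+k)\leq D_S(n+2)+2M\big(D_S(n+2)+e^{O(k^2)}L\big).\qedhere
\]
\end{proof}

\begin{coroll}\label{keycoroll}
Fix $d$ and $\mu>p$. Suppose that for all $S$ and all $n\geq0$ there is a frame of level $n$, rank $d$ and length $O(\mu^n)$.
\begin{itemize}
\item[(i)] If these frames have size $1$, then $D_S(n)=O(\mu^n)$.
\item[(ii)] If they have size $O(n+1)$, then $D_S(n)=O(\kappa^n)$ for each fixed $\kappa>\mu$.
\end{itemize}
\end{coroll}

\begin{proof}
(i) As $\mu>p$, we can fix $k\geq3$ with $Cp^k\leq\mu^{k-2}/2$. Put $f(m)=D_S(m)/\mu^m$. By (\ref{keyeqn}),
\[
f(m)\leq\tfrac12f(m-k+2)+O(1)\qquad(m\geq k).
\]
For $m<k$ we have $D_S(m)\leq\lvert\Gamma:K_k\rvert$. By induction $f$ is bounded independently of $S$.

(ii) Put $f(m)=D_S(m)/\kappa^m$. For large $m$, apply (\ref{keyeqn}) with $k=\lceil m^{1/3}\rceil$ and $n=m-k$ to get
\[
f(m)\leq O\big(m(p/\kappa)^k\big)f(m-k+2)+O\big(me^{Ck^2}(\mu/\kappa)^m\big).
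\]
Both $O$-terms tend to zero as $m\to\infty$, so we conclude as in (i).
\end{proof}

\section{Proofs for Grigorchuk's Group}\label{Grigsect}

We now construct frames of size $1$ and length $O(\lambda^n)$ in $\G$. Call a pair $g,h\in\Stab(n)$ \emph{$n$-admissible} if, for every vertex $v$ of level $n$,
\[
g_v\equiv ac,\qquad h_v\equiv ad\pmod{\G'}.
\]

\begin{lem}\label{squarelem}
If $(g,h)$ is $n$-admissible, then $(h^{-2}g^{-2},g^2)$ is $(n+1)$-admissible.
\end{lem}

\begin{proof}
Taking the section at a vertex of level $n$ is a homomorphism on $\Stab(n)$, so we may assume $n=0$. The map $\theta(f)=f_0f_1\G'$ is a homomorphism $\G\to\G/\G'$. It sends $a,c,d$ to the classes of $1,ad,b$ respectively. So $\theta(g)=ad\,\G'$ and $\theta(h)=b\,\G'$.

If $f\notin\Stab(1)$ then $f^2=(f_0f_1,f_1f_0)$, and both sections lie in the coset $\theta(f)$. This applies to $g$ and $h$. Hence the sections of $g^2$ are congruent to $ad$, and those of $h^{-2}g^{-2}$ to $b\cdot ad\equiv ac$.
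\end{proof}

Iterating this substitution and simply counting letters gives lengths $O((1+\sqrt5)^n)$. There is however systematic cancellation, which becomes visible when the pair is written in terms of three elements.

\begin{propn}\label{Grigpairs}
For every generating set $S$ of $\G$ and every $n\geq0$, there is an $n$-admissible pair of elements of length $O(\lambda^n)$.
\end{propn}

\begin{proof}
By (\ref{Grigfacts}) there are $X_0\in ac\,\G'$ and $Z_0\in ad\,\G'$ of length at most $3$. Put $Y_0=1$ and define
\[
X_{n+1}=Z_nY_n^{-1}Z_n,\qquad Y_{n+1}=X_nY_n^{-1}X_n,\qquad Z_{n+1}=Y_n.
\]
If $g=X_nY_n^{-1}$ and $h=Y_nZ_n^{-1}$, then
\begin{align*}
X_{n+1}Y_{n+1}^{-1}&=Z_nY_n^{-1}Z_nX_n^{-1}Y_nX_n^{-1}=h^{-2}g^{-2},\\
Y_{n+1}Z_{n+1}^{-1}&=X_nY_n^{-1}X_nY_n^{-1}=g^2.
\end{align*}
By Lemma \ref{squarelem} and induction, $(X_nY_n^{-1},Y_nZ_n^{-1})$ is $n$-admissible. The lengths satisfy, entry by entry,
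\[
\begin{pmatrix}\lvert X_{n+1}\rvert\\\lvert Y_{n+1}\rvert\\\lvert Z_{n+1}\rvert\end{pmatrix}
\leq
\begin{pmatrix}0&1&2\\2&1&0\\0&1&0\end{pmatrix}
\begin{pmatrix}\lvert X_n\rvert\\\lvert Y_n\rvert\\\lvert Z_n\rvert\end{pmatrix}.
\]
Since $\lambda^3=\lambda^2+2\lambda+4$, the positive vector $((\lambda-1)/2,1,1/\lambda)^T$ is an eigenvector of this matrix with eigenvalue $\lambda$. All three lengths are therefore $O(\lambda^n)$.
\end{proof}

Let $F$ be the free group of rank two. Let $F_0\leq F$ consist of the words whose exponent sums $i,j$ satisfy $i\equiv0\pmod2$ and $i\equiv j\pmod4$. This subgroup has index $8$, so it has a generating set $\omega_1,\ldots,\omega_9$, which we fix.

\begin{lem}\label{Grigframe}
If $(g,h)$ is $n$-admissible, then the tuple $(\omega_1(g,h),\ldots,\omega_9(g,h))$ is a frame of level $n$ and size $1$.
\end{lem}

\begin{proof}
Again we may assume $n=0$. The subgroup $J=\langle ac,ad\rangle$ is normalised by $a$, which inverts both generators, and $\G=J\langle a\rangle$. Its image in $\G/\G'$ has order $4$. So $J$ has index $2$ and contains $\G'$, and $J/\G'\cong C_2\times C_2$. As $J/K_2$ is a finite $2$-group with two generators, its Frattini subgroup is $\G'/K_2$. Hence evaluation at $(g,h)$ maps $F$ onto $J/K_2$.

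By (\ref{Grigfacts}), $J/K=\langle ad\rangle\times\langle b\rangle\cong C_4\times C_2$ and $\G'/K=\langle(ad)^2\rangle$. So modulo $K$ we have $g\equiv(ad)^{\pm1}b$ and $h\equiv(ad)^{\pm1}$. A word with exponent sums $i,j$ evaluates to $(ad)^{\pm i\pm j}b^i$. Whatever the signs, this is trivial exactly when the word lies in $F_0$. Thus $F_0$ is the full preimage of $K/K_2$, and so maps onto it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainGrig}]
Proposition \ref{Grigpairs} and Lemma \ref{Grigframe} give frames of every level $n$, with rank $9$, size $1$ and length $O(\lambda^n)$. Since $\lambda>2$, Corollary \ref{keycoroll}(i) yields $D_S(n)=O(\lambda^n)$. The upper bound on $\diam(Q)$ follows from Lemma \ref{quotientlem}.

Conversely, the ball of radius $\diam(Q)$ in the generators $a,b,c,d$ maps onto $Q$. So $\log\lvert Q\rvert\leq C\diam(Q)^{\alpha}$ by Theorem \ref{Barthm}.

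The two special cases follow from (\ref{indexeqn}) and from $\log\lvert\G:\gamma_n(\G)\rvert=\Theta(n)$. The latter holds because
\[
\log_2\lvert\G:\gamma_{2^m+1}(\G)\rvert=3\cdot2^{m-1}+2\qquad(m\geq2);
\]
see \cite{BarGri} and \cite[Theorem 3.2]{Brad}.
\end{proof}

\section{Proofs for the Gupta-Sidki Groups}\label{GSsect}

Let $\Gamma=\Gamma_{(p)}$. Call a pair $g,h\in\Stab(n)$ \emph{good} at a vertex $v$ of level $n$ if $g_v$ and $h_v$ generate $\Gamma$ modulo $K$.

\begin{lem}\label{GSframe}
Suppose we are given $r$ pairs of elements of $\Stab(n)$, of length at most $L$, such that at each vertex of level $n$ at least one pair is good. Then there is a frame of level $n$, rank $p^2+1$, size $r$ and length $O(L)$.
\end{lem}

\begin{proof}
Let $F$ be free of rank two. Fix a free basis of the subgroup $F'F^p$, which has index $p^2$ and rank $p^2+1$, and evaluate this basis at each pair. Every value of a word of $F'F^p$ in $\Gamma$ lies in $K$, so the resulting tuples lie in $K_n$. The Frattini subgroup of $\Gamma/K_2$ is $K/K_2$. So if $(g,h)$ is good at $v$, evaluation at $(g_v,h_v)$ maps $F$ onto $\Gamma/K_2$, and hence maps $F'F^p$ onto $K/K_2$.
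\end{proof}

We give two constructions of such pairs. The first parallels Section \ref{Grigsect}. Call a pair $g,h\in\Stab(n)$ \emph{$n$-admissible} if, for every $v$ of level $n$,
\[
e_a(g_v)\neq0,\qquad e_a(h_v)=0,\qquad e_b(h_v)\neq0.
\]
Such a pair is good at every vertex of level $n$. Regard functions $\Fp\to\Fp$ as polynomials of degree less than $p$. By (\ref{nueqn}), a pair $y,z\in\Stab(1)$ is $1$-admissible provided that
\begin{equation}\label{criterion}
\nu_y\text{ has degree exactly }1\quad\text{and}\quad\nu_z\text{ is a non-zero constant.}
\end{equation}

Let $q=(p-1)/2$. For $1\leq j\leq p$, let $m_j$ be the integer with $m_j\equiv j\pmod p$ and $1-q\leq m_j\leq q+1$. Note that $m_1=1$ and $m_2=2$. Define
\[
U(g,h)=gh^{m_1}gh^{m_2}\cdots gh^{m_p},\qquad T(g,h)=(gh)^2g^{-p}(gh)^{p-2}.
\]

\begin{lem}\label{GSsubstlem}
If $(g,h)$ is $n$-admissible, then $(U(g,h)^{-1},T(g,h))$ is $(n+1)$-admissible.
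\end{lem}

\begin{proof}
We may assume $n=0$. Let $s=e_a(g)$ and $t=e_b(h)=\sum_u\nu_h(u)$, both non-zero. Write
\[
U=\Big(\prod_{j=1}^pg^jh^{m_j}g^{-j}\Big)g^p.
\]
The element $g^p\in\Stab(1)$ commutes with $g$, so $\nu_{g^p}$ is constant by (\ref{shifteqn}). Hence, up to additive constants,
\[
\nu_U(i)=\sum_{j\in\Fp}j\,\nu_h(i+js)=s^{-1}\sum_{u\in\Fp}(u-i)\nu_h(u)=-s^{-1}t\,i.
\]
The element $T$ is conjugate to $g^{-p}(gh)^p=h^{g^{p-1}}\cdots h^gh$, so $\nu_T$ is the constant $t$. Now apply (\ref{criterion}).
\end{proof}

\begin{propn}\label{GSpairs}
For every generating set $S$ of $\Gamma$ and every $n\geq0$, there is an $n$-admissible pair of elements of length $O(\Lambda_p^n)$.
\end{propn}

\begin{proof}
For free letters $X,Y,Z$, put $g=XY^{-1}$ and $h=YZ^{-1}$. Then
\[
gh^m=XZ^{-1}(YZ^{-1})^{m-1}\quad(m\geq1),\qquad
gh^m=XY^{-1}(ZY^{-1})^{-m}\quad(m\leq0).
\]
So $U=U(g,h)$ is a word with $p$, $q^2+q$ and $q^2+q+1$ occurrences of $X^{\pm1}$, $Y^{\pm1}$ and $Z^{\pm1}$ respectively. For
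\[
T=T(g,h)=(XZ^{-1})^2(YX^{-1})^{p-1}YZ^{-1}(XZ^{-1})^{p-3}
\]
the corresponding numbers are $2p-2$, $p$ and $p$. Both words begin with $Y^*=(XZ^{-1})^2Y$. Put $X^*=U^{-1}Y^*$ and $Z^*=T^{-1}Y^*$; these are the inverses of what remains of $U$ and $T$ when this prefix is deleted. Then
\[
X^*(Y^*)^{-1}=U^{-1},\qquad Y^*(Z^*)^{-1}=T.
\]
As $q^2+q-1=(p^2-5)/4$, for any values of $X,Y,Z$ in $\Gamma$ we have
\[
\begin{pmatrix}\lvert X^*\rvert\\\lvert Y^*\rvert+\lvert Z^*\rvert\end{pmatrix}
\leq
\begin{pmatrix}p-2&(p^2-5)/4\\2p-2&p\end{pmatrix}
\begin{pmatrix}\lvert X\rvert\\\lvert Y\rvert+\lvert Z\rvert\end{pmatrix}.
\]
This matrix is positive, and its largest eigenvalue is $\Lambda_p$.

Start with $Y=1$ and with $X\in aK$, $Z\in b^{-1}K$ of length at most $p^2$. Apply $(X,Y,Z)\mapsto(X^*,Y^*,Z^*)$ a total of $n$ times. The resulting elements have length $O(\Lambda_p^n)$, and by Lemma \ref{GSsubstlem} the associated pair $(XY^{-1},YZ^{-1})$ is $n$-admissible.
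\end{proof}

The word $U$ has length of order $p^2$. For large $p$ it is cheaper to use random words of length $O(p)$, and to tolerate failure at many vertices. We use the following form of the random subproduct principle of \cite{BaLuSe}.

\begin{lem}\label{subsumlem}
Let $f_1,\ldots,f_M$ span $\Fp^2$, and let $w,w'\in\Fp^2$. If the $\epsilon_j,\epsilon_j'$ are independent and uniform in $\{0,1\}$, then $w+\sum\epsilon_jf_j$ and $w'+\sum\epsilon_j'f_j$ span $\Fp^2$ with probability at least $3/8$.
\end{lem}

\begin{proof}
Fix all the $\epsilon_j$ except those attached to two linearly independent vectors. This shows that the first sum is non-zero with probability at least $3/4$. If it is non-zero, some $f_j$ lies outside its span. For any values of the other coefficients, at least one of the two values of $\epsilon_j'$ puts the second sum outside that span.
\end{proof}

Let $W$ be the random word
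\[
W(g,h)=\prod_{j=0}^{p-1}g^{h^{\epsilon_j}}\cdot\prod_{j=0}^{p-1}h^{g^{\delta_j}},
\]
where the $\epsilon_j,\delta_j$ are independent and uniform in $\{0,1\}$. Each of the two products takes its values in $K$, and has length at most $2p+1$ after free reduction.

\begin{lem}\label{randomlem}
Let $g,h$ generate $\Gamma$ modulo $K$, and let $W,W'$ be independent copies of the random word. For each $i\in\Fp$, the pair $(W(g,h),W'(g,h))$ is good at $i$ with probability at least $3/8$.
\end{lem}

\begin{proof}
At least one of $e_a(g),e_a(h)$ is non-zero. We treat the case $s=e_a(g)\neq0$; the other is identical, using the second product in $W$. Let $z=g^hg^{-1}=[h,g^{-1}]$. The first product in $W$ is
\[
\prod_{j=0}^{p-1}(z^{\epsilon_j}g)=\Big(\prod_{j=0}^{p-1}g^jz^{\epsilon_j}g^{-j}\Big)g^p.
\]
By (\ref{shifteqn}), in additive notation,
\[
\pi_i(W(g,h))=w+\sum_{j=0}^{p-1}\epsilon_j\,\pi_{i+js}(z),
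\]
where $w$ does not depend on the $\epsilon_j$. Since $g$ and $h$ generate $\Gamma/K_1$, the conjugates of $z$ generate $K$ modulo $K_1$. The map $\pi_0$ is trivial on $K_1$, so by (\ref{shifteqn}) and (\ref{subdirecteqn}) the vectors $\pi_u(z)$, $u\in\Fp$, span $\Gamma/K$. Condition on the $\delta_j$ in both words, and apply Lemma \ref{subsumlem}.
\end{proof}

\begin{propn}\label{randompropn}
For every generating set $S$ of $\Gamma$ and every $n\geq0$, there are $O(n+1)$ pairs of elements of $\Stab(n)$, of length
\[
O\Big((n+1)\Big(\frac{32p+16}{3}\Big)^n\Big),
\]
such that at each vertex of level $n$ at least one pair is good.
\end{propn}

\begin{proof}
Start with two elements of $S$ which generate $\Gamma$ modulo $K$. Apply the map $(g,h)\mapsto(W(g,h),W'(g,h))$ a total of $n$ times, with fresh independent words each time. As $W$ takes its values in $K\leq\Stab(1)$, each application takes a pair in $\Stab(m)$ to a pair in $\Stab(m+1)$. So the final pair lies in $\Stab(n)$, and its elements have length at most $(4p+2)^n$. Applying Lemma \ref{randomlem} to the sections along the path to a vertex of level $n$, we see that the pair is good at that vertex with probability at least $(3/8)^n$.

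Take $M=\lceil(8/3)^n(1+n\log p)\rceil$ independent such pairs. The probability that at some vertex none is good is at most $p^n\exp(-(3/8)^nM)<1$. We may therefore fix elements $f_1,\ldots,f_{2M}\in\Stab(n)$, of length at most $(4p+2)^n$, whose sections at each vertex of level $n$ generate $\Gamma$ modulo $K$.

By Lemma \ref{subsumlem}, a pair of independent random subproducts $f_1^{\epsilon_1}\cdots f_{2M}^{\epsilon_{2M}}$ is good at any given vertex with probability at least $3/8$. Choose $r=O(n+1)$ with $p^n(5/8)^r<1$. Then some choice of $r$ such pairs includes a good one for every vertex. Their elements have length at most $2M(4p+2)^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainGS}]
Since $\Lambda_p>p$, Proposition \ref{GSpairs}, Lemma \ref{GSframe} and Corollary \ref{keycoroll}(i) give $D_S(n)=O(\Lambda_p^n)$. If $p\leq13$ then $\Lambda_p<p^{3/2}<11p$, so $\kappa_p=\Lambda_p$.

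If $p\geq17$, we can choose $\mu$ with $(32p+16)/3<\mu<11p$. Proposition \ref{randompropn} and Lemma \ref{GSframe} give frames of size $O(n+1)$ and length $O(\mu^n)$. By Corollary \ref{keycoroll}(ii), $D_S(n)=O((11p)^n)$.

In all cases $D_S(n)=O(\kappa_p^n)$, and Lemma \ref{quotientlem} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{centralGS}]
Write $[h,{}_jg]$ for the commutator $[\ldots[[h,g],g],\ldots,g]$ with $j$ copies of $g$. Let $(g,h)$ be $0$-admissible, with $s=e_a(g)$. The function $\nu_h$ has non-zero sum, so it has degree $p-1$. For $z\in\Stab(1)$ we have $\nu_{[z,g]}(i)=\nu_z(i-s)-\nu_z(i)$, and this operation lowers any positive degree by exactly one. By (\ref{criterion}), the map
\[
(g,h)\mapsto\big([h,{}_{p-2}g],[h,{}_{p-1}g]\big)
\]
takes $0$-admissible pairs to $1$-admissible pairs. Passing to sections, it takes $m$-admissible pairs to $(m+1)$-admissible pairs.

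Applying it $m$ times to $(a,b)$ gives an $m$-admissible pair in $\gamma_{i_m}(\Gamma)\times\gamma_{j_m}(\Gamma)$, where $i_0=j_0=1$ and
\[
i_{m+1}=(p-2)i_m+j_m,\qquad j_{m+1}=(p-1)i_m+j_m.
\]
The matrix of this recursion is positive, with characteristic polynomial $t^2-(p-1)t-1$. So $i_m=\Theta(\tau_p^m)$; for $p=3$ this rate appears in \cite{Bar05}. The first element of an $m$-admissible pair lies outside $\Stab(m+1)$. Hence $K_{m+3}\leq\gamma_{i_m}(\Gamma)$ by Lemma \ref{sandwichlem}.

Given $n$, take $m$ least with $i_m\geq n$. Then $\tau_p^m=O(n)$, and Lemma \ref{quotientlem} gives $\diam(\Gamma/\gamma_n(\Gamma))=O(\kappa_p^m)$, as required.
\end{proof}

\section{Spectral Gap and Growth}\label{growthsect}

If $S$ is a symmetric generating set of a finite group $G$, the normalised adjacency operator of the Cayley graph has spectral gap at least $(\lvert S\rvert\diam(G,S)^2)^{-1}$ \cite{DiaSal}. Our theorems therefore strengthen the estimates of \cite[Section 6]{Brad} as follows.

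\begin{coroll}
For every symmetric generating set $S$, the spectral gap of $\G/\Stab(n)$ is $\Omega(\lvert S\rvert^{-1}\lambda^{-2n})$, and that of $\Gamma_{(p)}/\Stab(n)$ is $\Omega_p(\lvert S\rvert^{-1}\kappa_p^{-2n})$.
\end{coroll}

Because our bounds hold for all generating sets, they also control the growth of any group with the same finite quotients.

\begin{coroll}
Let $\beta=\alpha$ if $\Gamma=\G$, and $\beta=\log p/\log\kappa_p$ if $\Gamma=\Gamma_{(p)}$. There is a constant $\rho>0$, depending only on $p$, with the following property. If a group $H$ maps onto $\Gamma/\Stab(n)$ for every $n$, then for every finite generating set $S$ of $H$ and every integer $R\geq1$,
\[
\lvert B_S(R)\rvert\geq\exp(\rho R^{\beta}).
\]
\end{coroll}

\begin{proof}
There is a constant $C$ with $\diam(\Gamma/\Stab(n))\leq Cp^{n/\beta}$ for all $n$. For large $R$, take $n$ maximal with $Cp^{n/\beta}\leq R$. Then $B_S(R)$ maps onto $\Gamma/\Stab(n)$, and (\ref{indexeqn}) gives the claim. For the remaining values of $R$, use $\lvert B_S(R)\rvert\geq2$ and decrease $\rho$.
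\end{proof}

Taking $H=\G$ recovers the growth exponent found by Erschler and Zheng \cite{ErsZhe}. More generally, in view of Theorem \ref{Barthm}, the growth type of $\G$ is the smallest among all finitely generated dense subgroups of its profinite completion.

\end{document}
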